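\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\operatorname{ord}}
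\newcommand{\dist}{\operatorname{dist}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ol}{\overline}
\newcommand{\lra}{\longrightarrow}

\title[Looijenga's conjecture on a finite cover]{Looijenga's affine covering conjecture holds on a finite cover of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Looijenga conjectured that the moduli space $M_g$ of smooth curves of genus $g\geq 2$ is a union of $g-1$ affine open subsets. We prove that this is true of a finite cover of $M_g$, in every genus and every characteristic. We obtain corresponding statements for pointed curves and for the universal Picard varieties. Over $\bC$ all these bounds are optimal.

We then deduce that the Dolbeault cohomological dimension of $M_g$ is $g-2$, which answers a question of Looijenga, and that a constructible sheaf on $M_g$ with $s$-dimensional support has no cohomology above degree $s+g-2$.
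\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and $g \geq 2$. We write $M_{g,r}$ for the coarse moduli space of smooth projective curves of genus $g$ over $k$ with $r$ distinct marked points, and $M_g := M_{g,0}$. If the points are allowed to coincide we obtain the space $C_g^r$. The universal Picard variety $\Pic_g^d$ is the coarse moduli space of curves with a line bundle of degree $d$.

Over $\bC$, the rational cohomology of these spaces is known in degrees which are small compared with $g$; for $\Pic_g^d$ this is the work of Ebert and Randal-Williams \cite{ERW}. In large degrees the basic facts are vanishing theorems. Harer \cite{Harer} showed that the mapping class group has virtual cohomological dimension $\dim M_g + (g-2)$. Diaz \cite{Diaz} showed that complete subvarieties of $M_g$ have dimension at most $g-2$, and Looijenga \cite{Loo95} that the tautological ring vanishes above codimension $g-2$. The following conjecture (see \cite{FL}) proposes a geometric reason for the number $g-2$.

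\begin{conj}[Looijenga]\label{conj}
The variety $M_g$ is a union of $g-1$ affine open subsets.
\end{conj}

We prove it after passing to a finite cover, in the following sense.

\begin{defn}
A \emph{variety} is an integral quasi-projective scheme over $k$. A \emph{finite cover} of a variety $M$ is a variety $S$ with a finite surjective morphism $S \to M$. It may be ramified.
\end{defn}

\subsection{Geometric results}

\begin{MainThm}\label{thm:A}
For every $g \geq 2$ and in every characteristic, $M_g$ has a finite cover which is a union of $g-1$ affine open subsets.
\end{MainThm}

Conjecture \ref{conj} was proved for $g \leq 5$ by Fontanari and Pascolutti \cite{FoP}. For $g \geq 6$ we know of no earlier construction, on $M_g$ or on any finite cover, even of an affine stratification with $g-1$ layers in the sense of Roth and Vakil \cite{RV}. The classical candidate, the Weierstrass flag, has strata which are almost never affine \cite{AM}. Proofs of Conjecture \ref{conj} and of its consequence for constructible sheaves were announced in the preprints \cite{Loo98, Loo12}. To our knowledge these were withdrawn, and the later literature \cite{Mondello, FuP, BBP} treats the conjecture as open.

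To each of our moduli spaces $M$ we attach the number $q(M)$ shown in Table \ref{table}.

\begin{table}[h]
\caption{}
\centering
\begin{tabular}{lcccc}
\toprule
$M$ & $M_g$ & $M_{g,r}$, $r \geq 1$ & $C_g^r$ & $\Pic_g^d$ \\ \midrule
$q(M)$ & $g-2$ & $g-1$ & $g-2+r$ & $2g-2$ \\ \bottomrule
\end{tabular}
\label{table}
\end{table}

\begin{MainThm}\label{thm:B}
Let $M$ be one of the spaces in Table \ref{table}.
\begin{enumerate}[(i)]
\item Some finite cover of $M$ is a union of $q(M)+1$ affine open subsets.
\item If $k=\bC$, no finite cover of $M$ is a union of fewer.
\end{enumerate}
\end{MainThm}

\begin{rem}
The open sets we construct need not descend to $M_g$, and we do not prove Conjecture \ref{conj} for $M_g$ itself. Its cohomological consequences, however, do descend along finite covers.
\end{rem}

\subsection{Cohomological results}

The \emph{Dolbeault cohomological dimension} of a complex orbifold is the largest degree in which some holomorphic vector bundle on it has non-zero cohomology. Looijenga asked whether it equals $g-2$ for $M_g$, and $g-1$ for $M_{g,r}$ with $r\geq 1$. The question is recorded by Mondello \cite{Mondello}, who proved the upper bounds $2g-2$ and $2g-1$.

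\begin{MainThm}\label{thm:C}
Let $k=\bC$ and let $M$ be one of the spaces in Table \ref{table}. Then $H^i(M^{\an};\cF)=0$ for every coherent analytic sheaf $\cF$ and all $i>q(M)$. The Dolbeault cohomological dimension of the corresponding orbifold is exactly $q(M)$.
\end{MainThm}

By a \emph{constructible sheaf} we mean either a constructible torsion sheaf in the \'etale topology or, when $k=\bC$, a sheaf of abelian groups in the classical topology which is locally constant on the strata of a finite algebraic stratification. In the second case the stalks are arbitrary.

\begin{MainThm}\label{thm:D}
Let $M$ be one of the spaces in Table \ref{table}, and $\cF$ be a constructible sheaf on $M$ whose support has dimension at most $s$. Then $H^i(M;\cF)=0$ for $i > s+q(M)$.
\end{MainThm}

For $M_g$ this is the bound on the cohomological excess sought in \cite{Loo12}; see also \cite{Chaudhuri}. It contains both Harer's upper bound and Diaz's theorem, and it extends the former to all subvarieties.

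\begin{cor}\label{cor:homotopy}
A closed subvariety $Z$ of the complex variety $M_g$ has the homotopy type of a CW complex of dimension at most $\max(3, \dim Z+g-2)$.
\end{cor}

\subsection{Relation to the universal Picard variety}

The cover in Theorem \ref{thm:A} is defined by one equation in $\Pic_g^0$. After a preliminary finite base change, we choose sections $x_2, \ldots, x_n$ of the universal curve which spread out whenever the curve degenerates. We then consider the $g$-tuples of points $(p, x_1, y_1, \ldots, y_{g-2})$ which satisfy the linear equivalence
\[
\sum_{j=1}^n w_j (x_j-p) + \sum_{i=1}^{g-2} w_{n+i}(y_i-p) \sim 0,
\]
where $w_1 \gg \cdots \gg w_n \gg w_{n+i} > 0$ are suitable integers. These tuples form a finite cover of $M_g$. We lift the points $y_i$ to an \'etale cover of the curve which has $g-1$ disjoint sections. The $g-2$ lifted points must miss one of these sections, and we show that the locus where they miss a given one is affine.

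Affineness comes from the theta bundle $\Theta$ on the universal Jacobian. In the notation of \cite{ERW} its Chern class is $-\kappa_{-1,2}$, which together with the Hodge class generates the second cohomology. The equation above gives isomorphisms between different pullbacks of $\Theta$, and hence divisors supported at infinity. In Proposition \ref{prop:key} we show that a weighted maximum of such divisors has the positivity we need.

Several of the ideas involved are old. The universal Jacobian already appears in Looijenga's proof in \cite{Loo95}, and Clader, Grushevsky, Janda and Zakharov \cite{CGJZ} derived the vanishing of the tautological ring from the relation $\Theta^{g+1}=0$. Grushevsky and Krichever \cite{GK} reproved Diaz's theorem by means of a closely related foliation of $M_{g,2}$. Lemmas \ref{lem:local} and \ref{lem:divisors} are forms of the Faltings--Hriljac formula and of Tate's limit argument, expressed through electrical networks as in Zhang \cite{Zhang} and boundary divisors as in Yuan--Zhang \cite{YZ}. The use of an \'etale cover to produce disjoint sections is due to Kodaira \cite{Kodaira}.

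\section{Line bundles on families of curves}\label{sec:bundles}

\subsection{Boundary divisors}

We write line bundles additively, and call the elements of $\Pic \otimes \bQ$ \emph{classes}. On a projective variety, $L \succeq L'$ means that $L-L'$ is nef.

A \emph{compactification} of a variety $U$ is a projective variety $\ol U$ containing $U$ as the complement of the support of an effective Cartier divisor. We use the following consequence of \cite[5.7.12]{RG}: if $U$ is open in a projective variety $U'$, then any morphism from $U$ to a projective scheme extends to a blow-up of $U'$ whose centre is disjoint from $U$. In particular, any two compactifications are dominated by a third. Recall also that if $E'$ is the exceptional divisor of such a blow-up and $A$ is ample on $U'$, then $A-tE'$ is ample for all small rational $t>0$.

A \emph{boundary divisor} on $U$ is a rational multiple of a Cartier divisor, on some compactification, whose restriction to $U$ is zero. We identify classes and divisors with their pullbacks to dominating compactifications. If $F$ is an effective boundary divisor with support $\ol U \setminus U$ and $E$ is any boundary divisor on $\ol U$, then $F \pm tE$ is effective with support $\ol U \setminus U$ for all small rational $t>0$.

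An \emph{arc} in $U$ is a $k$-morphism $\gamma : \operatorname{Spec} k(\!(t)\!) \to U$. It extends to $\operatorname{Spec} k[\![t]\!] \to \ol U$, and we call the image of the closed point its \emph{limit}. Every closed point of $\ol U$ is the limit of an arc. A boundary divisor $D$ has an order $\ord_\gamma D \in \bQ$ along each arc.

\begin{lem}\label{lem:boundary}
\leavevmode
\begin{enumerate}[(i)]
\item Given boundary divisors $D_1, \ldots, D_n$, there is a boundary divisor $D=\max_j D_j$ such that, on some compactification, the divisors $D-D_j$ are effective and their supports have no common point. In particular $\ord_\gamma D = \max_j \ord_\gamma D_j$.
\item If $\ord_\gamma D>0$ for every arc with limit outside $U$, then on some compactification $D$ is effective with support $\ol U \setminus U$.
\item Let $L$ be a class on a compactification $\ol U$ such that $L|_U$ is ample. Then there is a boundary divisor $E$ such that $L-E$ is ample on a compactification dominating $\ol U$. Consequently, the sum of an ample class on $U$ and the restriction of a nef class is ample on $U$.
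\end{enumerate}
\end{lem}

\begin{proof}
For (i), clear denominators and blow up the fractional ideal $\sum_j \cO(D_j)$. It becomes an invertible sheaf $\cO(D)$, which near each point is equal to one of the $\cO(D_j)$.

For (ii), apply (i) to $D$ and $0$ to write $D=D_+-D_-$, with $D_\pm$ effective and disjoint. By hypothesis every point outside $U$ lies on $D_+$, and so $D_-=0$.

For (iii), embed $U$ in a projective space by a multiple of $L|_U$, and let $U'$ be its closure. Some blow-up of $U'$ with centre disjoint from $U$ dominates $\ol U$. It carries an ample class which restricts to $L|_U$, and this differs from $L$ by a boundary divisor.
\end{proof}

\subsection{Families of curves}\label{sec:families}

We fix a normal projective variety $\ol B$ with a stable curve $\pi : \cC \to \ol B$ of genus $g$, such that the classifying map $\ol B \to \ol M_g$ is finite and surjective. Such a family exists, and its relative dualising sheaf $\omega$ has the following properties in every characteristic: $\det \pi_*(\omega^{\otimes a})$ is ample for some $a \geq 2$, and $\omega$ is nef. See \cite{Kollar} for existence and the first property, and \cite{Keel} for the second, which goes back to Arakelov. All of this persists if $\ol B$ is replaced by a normal finite cover.

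Let $C \to B$ be the restriction of $\cC$ to the locus of smooth fibres, and $J \to B$ be its Jacobian. We may assume that $C \to B$ has a section $o$ (the proof of Lemma \ref{lem:spread} produces one). The complement of $B$ is the support of the Cartier divisor $\delta$ of singular fibres. Compactifications of a variety $U$ over $B$ will always be taken to map to $\ol B$, and for an arc in $U$ we put
\[
\ell(\gamma) := \ord_\gamma \delta.
\]
If $U$ is proper over $B$, then $\delta$ has support $\ol U \setminus U$. In that case $\ell(\gamma)>0$ exactly when the limit of $\gamma$ is outside $U$, and every boundary divisor $E$ satisfies $|\ord_\gamma E| \leq c\, \ell(\gamma)$ for a constant $c$ independent of $\gamma$.

Suppose that we are given finitely many sections of $C_U \to U$. Over a suitable compactification, $C_U$ extends to a family of semistable curves in such a way that the sections extend into the smooth locus. (A nodal curve is semistable if each smooth rational component meets the others in at least two points.) Indeed, we may pull back the universal curve from Hassett's moduli space of weighted pointed stable curves \cite{Hassett}, with weights of sum at most $1$. We call such a family a \emph{model}. The sections are allowed to meet.

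On a model we use the Deligne pairing $\langle -,-\rangle$ of \cite{Deligne}, which is symmetric, bilinear and compatible with base change. For sections $z,z'$ it is the line bundle $\langle z,z'\rangle = z^*\cO(z')$ on $\ol U$, and $\langle z,z\rangle = -\omega_z$ where $\omega_z := z^*\omega$. For integer combinations $b,b'$ of the sections, both of degree zero, we put
\[
Q(b,b') := -\langle b,b'\rangle, \qquad Q(b) := Q(b,b).
\]

\begin{lem}\label{lem:numerical}
Let $T \to \ol U$ be a morphism from a smooth connected projective curve.
\begin{enumerate}[(i)]
\item If $z$ and $z'$ are not identically equal over $T$, then $\langle z,z'\rangle \cdot T \geq 0$. If they lie on different components of the geometric generic fibre over $T$, then $\langle z,z'\rangle \cdot T = 0$.
\item The classes $\omega_z$ and $\omega_z+\langle z,z'\rangle$ are nef.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the degree counts the intersections of the two sections. Sections through the smooth locus which lie on different components cannot meet. The dualising sheaf of a model is pulled back from $\cC$, so $\omega_z$ is nef. The last class has non-negative degree on $T$ by (i), unless $z=z'$ over $T$, in which case its degree is zero.
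\end{proof}

\begin{lem}\label{lem:omega}
The line bundle $\omega$ is ample on $C$.
\end{lem}

\begin{proof}
Take $U=C$ with its tautological section $z$, so that $\omega_z|_U=\omega$, and choose a model, whose projection we also denote by $\pi$. Let $a \geq 2$ be such that $\lambda_a := \det \pi_*(\omega^{\otimes a})$ is ample on $B$, and let $\rho$ be the rank of $\pi_*(\omega^{\otimes a})$. For $i>a(2g-2)$, consider the vector bundle
\[
V := \pi_*\big(\omega^{\otimes a}/\omega^{\otimes a}(-iz)\big)
\]
on $\ol U$. It is filtered by powers of $\omega_z$, so $(\wedge^\rho V)^\vee \otimes \omega_z^{\otimes c}$ is nef for large $c$.

Over $U$ the map $\pi_*(\omega^{\otimes a}) \to V$ is injective on fibres, so $\lambda_a$ is a line subbundle of $\wedge^\rho V$. On a dominating compactification it extends to a line subbundle $\lambda'$. Then $c\,\omega_z-\lambda'$ is a quotient of a nef bundle, and so is nef. As $\omega$ is relatively ample, $\omega+t\lambda_a$ is ample on $C$ for large $t$. By Lemma \ref{lem:boundary} (iii), so is $(1+tc)\omega = (\omega+t\lambda_a)+t(c\,\omega-\lambda_a)$.
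\end{proof}

\subsection{The theta bundle}

If $L$ is a line bundle of fibrewise degree zero on $C_U$, then $\langle L,L\rangle$ is canonically unchanged when $L$ is twisted by a line bundle from $U$, and automorphisms of $L$ act trivially on it. Hence there is a line bundle $\Theta$ on $J$ with canonical isomorphisms $[L]^*\Theta \cong -\langle L,L\rangle$. On each fibre of $J \to B$ it is numerically twice the theta divisor, so it is relatively ample.

Thus $Q(b)$ is an extension of $[b]^*\Theta$ to $\ol U$. This extension depends on the divisor $b$, and not just on the section $[b]$ of the Jacobian. We now describe how.

An arc $\gamma$ pulls a model back to a semistable curve over $k[\![t]\!]$. Let $\Gamma_\gamma$ be the dual graph of its special fibre, where a node $uv=t^i$ gives an edge of length $i$. The total length is $\ell(\gamma)$, and each section determines a vertex. Resolving the nodes subdivides the edges and yields the minimal regular model. So the metric graph, with the points given by the sections, is independent of the model.

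For $b$ of degree zero there is a function $\phi_b$ on the vertices, unique up to a constant, such that for every vertex $v$
\[
\sum_{\text{edges } vv'} \frac{\phi_b(v)-\phi_b(v')}{\operatorname{length}(vv')} = \deg(b|_v).
\]
The \emph{energy pairing} $e_\gamma(b,b') := \phi_b(b')$ is symmetric, bilinear and unchanged by subdivision. The energy $e_\gamma(b) := e_\gamma(b,b)$ is the maximum, over all functions $\phi$ on the vertices, of
\[
2\phi(b) - \sum_{\text{edges } vv'} \frac{(\phi(v)-\phi(v'))^2}{\operatorname{length}(vv')}.
\]
For any sections $p,z,z'$ we have
\begin{gather}
0 \leq e_\gamma(z-p,z'-p) \leq e_\gamma(z-p) \leq \ell(\gamma), \label{eq:maxprinciple}\\
\dist(p,z)^2 \leq \ell(\gamma)\, e_\gamma(z-p). \label{eq:distance}
\end{gather}
The first two inequalities hold because $\phi_{z-p}$ attains its minimum at $p$ and its maximum at $z$. The third holds because $e_\gamma(z-p)$ is the effective resistance between $p$ and $z$, which is at most their distance. For (\ref{eq:distance}), take $\phi$ to be $\dist(p,z)/\ell(\gamma)$ times the distance from $p$.

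\begin{lem}\label{lem:local}
Let $\xi$ be a non-zero vector in the fibre of $\Theta$ at the point $[b]\circ\gamma \in J(k(\!(t)\!))$, and let $v_b(\xi)$ be its order of vanishing as a rational section of $\gamma^*Q(b)$. Then $v_b(\xi)-e_\gamma(b)$ depends only on this point of $J$ and on $\xi$.
\end{lem}

\begin{proof}
Let $b'$ be another divisor, possibly defined over another variety, which gives the same point of $J$. On the minimal regular model, an isomorphism on the generic fibre extends to $\cO(b) \cong \cO(b'+V)$, where $V=\sum_v \phi(v)F_v$ is a combination of the components of the special fibre. Comparing degrees on the components shows that $\phi=-\phi_{b-b'}$ up to a constant. Under the induced identification of generic fibres, $\langle b,b\rangle$ is the twist of $\langle b',b'\rangle$ by the closed point taken with multiplicity
\[
2b'\cdot V+V\cdot V = (b+b')\cdot V = -e_\gamma(b-b',b+b') = e_\gamma(b')-e_\gamma(b).
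\]
Dualising gives $v_b(\xi)-v_{b'}(\xi)=e_\gamma(b)-e_\gamma(b')$.
\end{proof}

\begin{lem}\label{lem:divisors}
Let $\ol U$ be a compactification carrying a model, and $H$ be an ample class on it.
\begin{enumerate}[(i)]
\item If $[b]=[b']$ on a closed subvariety $S \subset U$, then the restriction of $Q(b)-Q(b')$ is the class of a boundary divisor on $S$ whose order along each arc $\gamma$ is $e_\gamma(b)-e_\gamma(b')$.
\item For every $b$ of degree zero and every rational $\varepsilon>0$, there is a boundary divisor $R$ on $U$ such that
\[
Q(b)-R \succeq -\varepsilon H \quad\text{and}\quad |\ord_\gamma R-e_\gamma(b)| \leq \varepsilon\, \ell(\gamma) \text{ for all arcs } \gamma.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take the divisor of the canonical isomorphism $Q(b)|_S \cong Q(b')|_S$ and apply Lemma \ref{lem:local}.

For (ii), choose a line bundle $L$ on $\ol B$ such that $\Theta+L$ is ample on $J$. Some multiple $\nu(\Theta+L)$ is the pullback of $\cO(1)$ along a morphism $J \to \bP^h$. So $\Theta$ is the pullback of the class $\ol\Theta := \frac{1}{\nu}\cO(1)-L$ on $\ol B \times \bP^h$. For any $U$ and $b$, the map $[b] : U \to J \to \ol B \times \bP^h$ extends to a compactification, and the identification of the two classes over $U$ gives a boundary divisor $E(b)$ of class $Q(b)-[b]^*\ol\Theta$. By Lemma \ref{lem:local}, the number
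\begin{equation}\label{eq:defect}
\ord_\gamma E(b)-e_\gamma(b)
\end{equation}
depends only on the arc $[b]\circ\gamma$ in $J$.

We claim that (\ref{eq:defect}) is at most $c\,\ell(\gamma)$ in absolute value, with $c$ independent of $U$, $b$ and $\gamma$. First let $U$ be the $g$-fold fibre power of $C$ over $B$, with $b=\sum_i (z_i-o)$. Here such a bound holds by (\ref{eq:maxprinciple}) and the properness of $U$ over $B$. This $U$ surjects onto $J$, so every arc in $J$ lifts to it after a finite extension of $k(\!(t)\!)$. Such an extension multiplies (\ref{eq:defect}) and $\ell(\gamma)$ by the same ramification index, and the claim follows.

Now put $R := E(Nb)/N^2$ for a large integer $N$. As $Q$ and $e_\gamma$ are quadratic, we have $|\ord_\gamma R-e_\gamma(b)| \leq c\,\ell(\gamma)/N^2$ and $Q(b)-R = [Nb]^*\ol\Theta/N^2 \succeq -L/N^2$.
\end{proof}

\section{The finite cover}\label{sec:cover}

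\subsection{Sections which spread out}

\begin{lem}\label{lem:spread}
After replacing $\ol B$ by a normal finite cover, there are sections $x_2, \ldots, x_n$ of $C \to B$ with the following properties.
\begin{enumerate}[(i)]
\item At no point of $B$ are they all equal.
\item For each arc $\gamma$ in $B$, two of them have distance at least $\ell(\gamma)/(6g)$ in $\Gamma_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cI \subset \cO_\cC$ be the ideal of the subscheme of nodes. Near a node, $\cC$ is \'etale locally given over $\ol B$ by an equation $uv=f$, and $\cI=(u,v)$. Fix a very ample line bundle $\cO(1)$ on $\cC$. For large $i$, both $\cI(i)$ and $\cO(i)$ are globally generated, and their global sections restrict to a space of dimension greater than $\dim B$ on each smooth fibre. So a general section of either sheaf vanishes identically on no smooth fibre, and its zero divisor is finite and flat over $B$. We use two kinds of such divisors.

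At a given node, a general section of $\cI(i)$ has the form $\alpha u+\beta v$ with $\alpha,\beta$ units. For a fixed section this is an open condition on the node. So there are finitely many divisors such that at every node one of them has this form.

Over a given point of $\ol B$, two general sections of $\cO(i)$ have zero divisors which avoid each other and the nodes. This is an open condition on the point. So finitely many such pairs suffice for all points of $\ol B$.

Replace $\ol B$ by its normalisation in a finite extension of its function field over which all points of these divisors on the generic fibre are rational. As $B$ is normal and the divisors are finite over $B$, these points extend to sections $x_2, \ldots, x_n$ over $B$. By flatness, each divisor is set-theoretically a union of such sections over $B$. The pairs of disjoint divisors give (i).

For (ii) we may assume that $\ell(\gamma)>0$. The stable special fibre has at most $3g-3$ nodes, so one of them gives an edge of length $\ell' \geq \ell(\gamma)/(3g-3)$. One of our divisors has equation $\alpha u+\beta v=0$ there. It passes through the node and contains neither branch, so it has a horizontal component through the node, which is one of the $x_j$. Along $x_j$ we have $\ord u=\ord v=\ell'/2$, so $x_j$ lies at the midpoint of the edge. Another of the sections reduces to a smooth point of the stable fibre, and so lies at a vertex of its dual graph. The distance between the two is at least $\ell'/2$.
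\end{proof}

\subsection{Finite Abel--Jacobi maps}

The usual map from the $g$-th power of a curve to its Jacobian has fibres of positive dimension. These disappear when the points are given general weights.

\begin{lem}\label{lem:finite}
There is a dense open set $\Omega \subset \bR^g$, stable under positive scaling, such that for $c \in \Omega \cap \bZ^g$ and every closed point $\beta \in B$ the map
\[
(C_\beta)^g \lra J_\beta, \qquad (z_1, \ldots, z_g) \longmapsto \Big[\sum_i c_i(z_i-o)\Big]
\]
is finite and surjective.
\end{lem}

\begin{proof}
The pullback of $\Theta$ along this map is $\Theta_c := \sum_{i,j} c_ic_j\, Q(z_i-o,z_j-o)$. This formula defines a real class for every $c \in \bR^g$, which is nef on each fibre by homogeneity and continuity. Let $\Omega$ be the interior of the set of $c$ for which $\Theta_c$ is ample on every fibre. For integral $c \in \Omega$ the map contracts no curve, so it is finite, and it is then surjective for reasons of dimension. It remains to see that $\Omega$ contains every vector $c^0$ whose coordinates are algebraically independent over $\bQ$.

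Let $V \subset (C_\beta)^g$ be a subvariety of dimension $s>0$. Then $\Theta_c^s \cdot V$ is a polynomial in $c$ with integer coefficients. Choose $s$ factors onto whose product $V$ surjects, and let $c$ be the indicator vector of this set of factors. As $s \leq g$, the map $(C_\beta)^s \to J_\beta$ is generically finite, so the polynomial is positive at this $c$. It is therefore non-zero, and hence positive, at $c^0$. The Nakai--Moishezon criterion holds for real classes \cite{CP, FM}, so $\Theta_{c^0}$ is ample on $(C_\beta)^g$.

Consider the classes $\sum_{i,j} t_{ij}\,Q(z_i-o,z_j-o)$, indexed by real matrices $(t_{ij})$. There are finitely many rational matrices whose classes are ample on $(C_\beta)^g$ and whose convex hull is a neighbourhood of $(c^0_ic^0_j)$. These classes remain ample on the fibres over a Zariski neighbourhood of $\beta$. Finitely many such neighbourhoods cover $B$, and so $c^0 \in \Omega$.
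\end{proof}

\subsection{Construction of the cover}\label{sec:construction}

Fix an integer $h \geq g-1$ and sections $x_2, \ldots, x_n$ as in Lemma \ref{lem:spread}. Choose an integer $\nu$, invertible in $k$, with $\nu^{2g} \geq h$, and replace $\ol B$ by a normal finite cover such that $J[\nu]$ is constant over $B$. Let $\widetilde C \to C$ be the pullback of multiplication by $\nu$ on $J$ along $z \mapsto [z-o]$. This is a finite \'etale cover, and $\widetilde C \to B$ is a smooth projective family of connected curves. The preimage of $o$ is $J[\nu]$, so we may choose \emph{pairwise disjoint} sections $s_1, \ldots, s_h$ of $\widetilde C \to B$.

We set
\[
X := C \times_B C \times_B \underbrace{\widetilde C \times_B \cdots \times_B \widetilde C}_{g-2},
\]
with coordinates $(p, x_1, y_1, \ldots, y_{g-2})$. Put $m := n+g-2$, and let $x_{n+i}$ be the image of $y_i$ in $C$. The curve $C_X \to X$ thus has sections $p, x_1, \ldots, x_m$, and we write
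\[
b_j := x_j-p \qquad (1 \leq j \leq m).
\]
For $1 \leq \alpha \leq h$, let $Y_\alpha$ be the effective Cartier divisor $\sum_{i=1}^{g-2}\{y_i=s_\alpha\}$ on $X$. Since the sections $s_\alpha$ are disjoint,
\begin{equation}\label{eq:pigeonhole}
\text{each point of $X$ lies on at most $g-2$ of the divisors $Y_\alpha$.}
\end{equation}

Fix a compactification $\ol X$ carrying a model. After blowing up the closures of the $Y_\alpha$, we may assume that they extend to effective Cartier divisors $\ol Y_\alpha$. Fix also an ample class $H$ on $\ol X$ such that
\begin{equation}\label{eq:H}
H \succeq Q(b_i,b_j) \qquad (1 \leq i,j \leq m).
\end{equation}
By Lemma \ref{lem:numerical}, the classes
\[
\psi := \omega_p+\langle p,x_1\rangle, \qquad P := \tfrac{1}{2}(\omega_p+\psi)
\]
are nef. None of these choices involves the weights, to which we now turn.

\begin{defn}
Let $\eta>0$ be rational. A vector $w=(w_1, \ldots, w_m)$ of positive integers is \emph{$\eta$-admissible} if the morphism $[\sum_{j=1}^m w_jb_j] : X \to J$ is finite and surjective, and
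\begin{equation}\label{eq:weights}
w_1>\cdots>w_n, \qquad \Big(\sum_{i=j+1}^m w_i\Big)^2 < \eta\, w_jw_n \quad (1 \leq j \leq n).
\end{equation}
\end{defn}

Such vectors exist for every $\eta$. The inequalities (\ref{eq:weights}) define an open subset of $\bR_{>0}^m$ which is stable under scaling, and one sees that it is non-empty by choosing $w_n, w_{n-1}, \ldots, w_1$ successively large. The coefficients of the $g$ free points in $\sum_j w_jb_j$ form the vector
\[
c(w)=\Big(-\sum_{j=1}^m w_j,\ w_1,\ w_{n+1}, \ldots, w_m\Big).
\]
The linear map $w \mapsto c(w)$ is surjective, as $n \geq 2$. So there is an integral $w$ satisfying (\ref{eq:weights}) with $c(w) \in \Omega$. On each fibre over $B$, the proper morphism $X \to J$ is then the composite of a finite cover, the map of Lemma \ref{lem:finite} and a translation.

If $w$ is $\eta$-admissible, the preimage in $X$ of the zero section of $J$ is finite and surjective over $B$. We let $S \subset X$ be an irreducible component of this preimage which surjects onto $B$, with its reduced structure. Thus $S$ is a finite cover of $M_g$, and
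\begin{equation}\label{eq:relation}
\Big[\sum_{j=1}^m w_jb_j\Big]=0 \quad\text{on } S.
\end{equation}

\subsection{A positive boundary divisor}

Put $c_0 := (12g)^{-2}$. The next proposition is the main step. The essential point is that its constants do not depend on $w$.

\begin{prop}\label{prop:key}
Suppose that $\eta \leq c_0/(10\cdot 7^n)$, and let $S$ be obtained from an $\eta$-admissible vector. Then there is a boundary divisor $D$ on $S$ such that
\begin{enumerate}[(i)]
\item $\ord_\gamma D \geq \tfrac{1}{2}c_0\,\ell(\gamma)$ for every arc $\gamma$ in $S$;
\item $D \succeq P-2\cdot 7^n\eta H$.
\end{enumerate}
\end{prop}

We first define $D$. For $0 \leq j \leq n$ put
\[
a_j := \sum_{i=1}^j w_ib_i, \qquad a'_j := \sum_{i=j+1}^m w_ib_i.
\]
Let $1 \leq j \leq n$. By (\ref{eq:relation}) we have $[a_j]=[-a'_j]$ on $S$. So Lemma \ref{lem:divisors} (i) gives a boundary divisor $G_j$ on $S$ of class $Q(a_j)-Q(a'_j)$ and of order $e_\gamma(a_j)-e_\gamma(a'_j)$. Let $R_j$ be the restriction to $S$ of the boundary divisor given by Lemma \ref{lem:divisors} (ii) for $b=a_{j-1}$ and $\varepsilon=\eta w_jw_n$. We define
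\[
D_j := \frac{G_j-R_j}{w_jw_n}, \qquad D := \max_{1 \leq j \leq n} 7^{n-j}D_j.
\]

By (\ref{eq:weights}), together with (\ref{eq:maxprinciple}) and (\ref{eq:H}) respectively,
\[
0 \leq e_\gamma(a'_j) \leq \eta w_jw_n\,\ell(\gamma), \qquad Q(a'_j) \preceq \eta w_jw_n H.
\]
Expanding $e_\gamma(a_j)-e_\gamma(a_{j-1})$ and $Q(a_j)-Q(a_{j-1})$, we find that
\begin{equation}\label{eq:Dj}
|\ord_\gamma D_j-f_j(\gamma)| \leq 2\eta\,\ell(\gamma), \qquad D_j \succeq L_j-2\eta H,
\end{equation}
where
\begin{align*}
f_j(\gamma) &:= \frac{w_j}{w_n}\,e_\gamma(b_j)+2\sum_{i<j}\frac{w_i}{w_n}\,e_\gamma(b_i,b_j),\\
L_j &:= \frac{w_j}{w_n}\,Q(b_j)+2\sum_{i<j}\frac{w_i}{w_n}\,Q(b_i,b_j).
\end{align*}
All the ratios $w_i/w_n$ in these formulas are at least $1$. Explicitly,
\begin{equation}\label{eq:expand}
\begin{aligned}
Q(b_j) &= \omega_p+\omega_{x_j}+2\langle p,x_j\rangle,\\
Q(b_i,b_j) &= \omega_p+\langle p,x_i\rangle+\langle p,x_j\rangle-\langle x_i,x_j\rangle.
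\end{aligned}
\end{equation}
Because of the terms $-\langle x_i,x_j\rangle$, the class $L_j$ need not be nef. The next lemma shows that, at the boundary, the maximum defining $D$ selects an index for which these terms vanish.

\begin{lem}\label{lem:maximum}
Let $\gamma$ be an arc in $S$ with $\ell(\gamma)>0$. Then $\ord_\gamma D \geq \frac{4}{5}c_0\,\ell(\gamma)$. If $j$ is such that $\ord_\gamma D=7^{n-j}\ord_\gamma D_j$, then the vertex of $\Gamma_\gamma$ given by $x_j$ is different from those given by $p, x_1, \ldots, x_{j-1}$.
\end{lem}

\begin{proof}
We omit $\gamma$ from the notation, and put $\mu := \max_{i \leq n} 7^{n-i}f_i$. By (\ref{eq:maxprinciple}),
\begin{equation}\label{eq:flower}
f_i \geq \frac{w_i}{w_n}\,e(b_i) \geq e(b_i).
\end{equation}
By Lemma \ref{lem:spread} (ii), one of $x_2, \ldots, x_n$ has distance at least $\ell/(12g)$ from $p$. So (\ref{eq:distance}) gives $\mu \geq c_0\ell>0$. By (\ref{eq:Dj}) and the bound on $\eta$, each $7^{n-i}\ord D_i$ differs from $7^{n-i}f_i$ by at most $\mu/5$. Hence $\ord D \geq \frac{4}{5}\mu$, which gives the first claim. For $j$ as in the statement we also obtain $7^{n-j}f_j \geq \frac{3}{5}\mu$.

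If $x_j$ and $p$ gave the same vertex, we would have $f_j=0$, which is impossible. Suppose that $x_j$ and $x_l$ give the same vertex for some $l<j$. Then $w_je(b_j) \leq w_le(b_l)$. Moreover $e(b_i,b_j) \leq e(b_i)$ for all $i$, so (\ref{eq:flower}) gives $f_j \leq 3\sum_{i<j}f_i$. Therefore
\[
7^{n-j}f_j \leq 3\sum_{i<j}7^{i-j}\mu \leq \tfrac{1}{2}\mu,
\]
which is again impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Part (i) follows from Lemma \ref{lem:maximum}, as both sides vanish when $\ell(\gamma)=0$.

For (ii), choose a compactification $\ol S$ mapping to $\ol X$ on which $D$ is as in Lemma \ref{lem:boundary} (i). Let $T$ be the normalisation of an irreducible curve in $\ol S$. We will find an index $j \leq n$ such that $T$ does not map into the support of $D-7^{n-j}D_j$, and
\begin{equation}\label{eq:goal}
L_j\cdot T \geq \max(\omega_p\cdot T,\ \psi\cdot T).
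\end{equation}
Given this, $L_j \cdot T \geq P\cdot T \geq 0$, and (\ref{eq:Dj}) yields
\[
D\cdot T \geq 7^{n-j}D_j\cdot T \geq P\cdot T-2\cdot 7^n\eta\, H\cdot T,
\]
as required.

\emph{Case 1: the image of $T$ meets $S$.} The condition on the support holds for every $j$. By Lemma \ref{lem:spread} (i), there is a smallest $j \leq n$ such that $x_j$ is not identically equal to $p$ over $T$. For $i<j$ the divisor $b_i$ is zero over $T$, so $Q(b_i,b_j)\cdot T=0$. By (\ref{eq:expand}) and Lemma \ref{lem:numerical},
\[
L_j\cdot T \geq (\omega_p+\langle p,x_j\rangle)\cdot T \geq \omega_p\cdot T.
\]
If $j=1$, the middle term is $\psi\cdot T$. If $j>1$, then $x_1=p$ over $T$, so $\psi\cdot T=0$. This proves (\ref{eq:goal}).

\emph{Case 2: the image of $T$ lies in $\ol S \setminus S$.} Choose a closed point $\tau \in T$ so general that any two of our sections which lie on the same component of the geometric generic fibre over $T$ also lie on the same component of the fibre over $\tau$. By Lemma \ref{lem:boundary} (i), there is a $j$ such that the image of $\tau$ is not in the support of $D-7^{n-j}D_j$. Let $\gamma$ be an arc in $S$ whose limit is the image of $\tau$. Then $\ell(\gamma)>0$ and $\ord_\gamma D=7^{n-j}\ord_\gamma D_j$.

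By Lemma \ref{lem:maximum}, the component of the fibre over $\tau$ which contains $x_j$ contains none of $p, x_1, \ldots, x_{j-1}$. The same then holds in the geometric generic fibre, so by Lemma \ref{lem:numerical}
\[
\langle p,x_j\rangle\cdot T=0, \qquad \langle x_i,x_j\rangle\cdot T=0 \quad (i<j).
\]
Substituting in (\ref{eq:expand}), we obtain
\[
L_j\cdot T \geq \omega_p\cdot T+2\sum_{i<j}(\omega_p+\langle p,x_i\rangle)\cdot T,
\]
where every term on the right is non-negative. If $j>1$, the summand for $i=1$ is $\psi\cdot T$. If $j=1$, then $\psi\cdot T=\omega_p\cdot T$. This proves (\ref{eq:goal}).
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B} (i)}

\begin{thm}\label{thm:affine}
If $\eta$ is small enough and $S$ is obtained from an $\eta$-admissible vector, then $U_\alpha := S \setminus Y_\alpha$ is affine for every $1 \leq \alpha \leq h$.
\end{thm}

\begin{proof}
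It is enough to treat one value of $\alpha$. We begin on $X$, before the weights are chosen.

On $C \times_B C$, the class $\psi$ is relatively ample for the projection to the factor with coordinate $p$. By Lemma \ref{lem:omega}, the class $t\omega_p+\psi$ is therefore ample for large $t$. Adding $(t-1)\psi$ and using Lemma \ref{lem:boundary} (iii), we see that $P$ is ample on $C \times_B C$. The divisor $Y_\alpha$ is relatively ample for $X \to C \times_B C$, so $cP+Y_\alpha$ is ample on $X$ for some integer $c>0$.

By Lemma \ref{lem:boundary} (iii), there are a compactification $\ol X_\alpha$ dominating $\ol X$, a boundary divisor $E$ on it and a rational $\varepsilon>0$ such that
\[
A := cP+\ol Y_\alpha-E-\varepsilon H
\]
is ample on $\ol X_\alpha$. As $X$ is proper over $B$, there is a rational $\sigma>0$ with
\[
\sigma c \leq 1, \qquad \sigma\,|\ord_\gamma E| \leq \tfrac{1}{4}c_0\,\ell(\gamma) \text{ for all arcs $\gamma$ in $X$.}
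\]
We now require that $\eta \leq c_0/(10\cdot 7^n)$ and $2\cdot 7^n\eta \leq \sigma\varepsilon$.

Let $D$ be given by Proposition \ref{prop:key}. The boundary divisor $F := D-\sigma E$ on $S$ satisfies $\ord_\gamma F \geq \frac{1}{4}c_0\,\ell(\gamma)$. As $P$ and $H$ are nef,
\begin{equation}\label{eq:final}
F+\sigma\ol Y_\alpha \succeq \sigma cP-\sigma\varepsilon H-\sigma E+\sigma\ol Y_\alpha = \sigma A.
\end{equation}
By Lemma \ref{lem:boundary} (ii), there is a compactification $\ol S$ on which $F$ is effective with support $\ol S \setminus S$. Passing to a dominating compactification, we may assume that $\ol S$ is a blow-up of the closure of $S$ in $\ol X_\alpha$, with centre disjoint from $S$. Let $E'$ be its exceptional divisor. For small rational $t>0$, the class $\sigma A-tE'$ is ample on $\ol S$, and $F-tE'$ is still effective with support $\ol S \setminus S$.

If $S \subset Y_\alpha$ there is nothing to prove. Otherwise, $(F-tE')+\sigma\ol Y_\alpha$ is an effective divisor on $\ol S$ with support $\ol S \setminus U_\alpha$, and it is ample by (\ref{eq:final}). So $U_\alpha$ is affine.
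\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $h=g-1$. By (\ref{eq:pigeonhole}), the affine open sets $U_1, \ldots, U_{g-1}$ cover the finite cover $S$ of $M_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (i)]
Take $h=g-1+r$, and let $S_r$ be the $r$-fold fibre power of $\widetilde C_S$ over $S$. This is a finite cover of $C_g^r$. A point of $S_r$ determines $g-2+r$ points on a fibre of $\widetilde C$, and these must all miss one of the sections $s_\alpha$. The open set on which they all miss $s_\alpha$ is affine over $U_\alpha$, because $\widetilde C \setminus s_\alpha \to B$ is an affine morphism. So $S_r$ is a union of $g-1+r$ affine open subsets.

For $r \geq 1$, forgetting all but the first point defines an affine morphism from the moduli stack of smooth $r$-pointed curves to that of $1$-pointed curves. Pulling back $S_1$ gives a finite cover of $M_{g,r}$ which is a union of $g$ affine open subsets.

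Finally, Lemma \ref{lem:finite}, followed by translation by $d\cdot o$, makes $S_g$ a finite cover of $\Pic_g^d$. It is a union of $2g-1$ affine open subsets.
\end{proof}

\section{Cohomological consequences}\label{sec:cohomology}

\subsection{Proof of Theorems \ref{thm:D} and \ref{thm:B} (ii)}

We use Artin's vanishing theorem: a constructible sheaf on an affine variety whose support has dimension at most $s$ has no cohomology above degree $s$. See \cite[Expos\'e XIV]{SGA4} for the \'etale topology and \cite{Nori} for the classical one. Theorem \ref{thm:D} follows from Theorem \ref{thm:B} (i) and the next lemma.

\begin{lem}\label{lem:descent}
Let $f : S \to M$ be a finite cover of a variety, with $S$ a union of $q+1$ affine open subsets. If $\cF$ is a constructible sheaf on $M$ supported on a closed subset $Z$ of dimension at most $s$, then $H^i(M;\cF)=0$ for $i>s+q$.
\end{lem}

\begin{proof}
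Intersections of affine open subsets of $S$ are affine. So the corresponding statement for $S$ follows from Artin's theorem and the Mayer--Vietoris spectral sequence.

On $M$ we argue by induction on $s$ and, for fixed $s$, by descending induction on $i$, starting above $2\dim M$. Choose a dense open $V \subset Z$ over which $f$ is, up to a universal homeomorphism, finite \'etale. Let $\cG$ be the extension by zero of $f^*(\cF|_V)$ to $S$. Summing over the fibres gives a map $f_*\cG \to \cF$ which is surjective over $V$. Its cokernel is supported on $Z \setminus V$, and so has no cohomology in degree $i$, by the induction on $s$. Its kernel $\cK$ is supported on $Z$, so $H^{i+1}(M;\cK)=0$ by the induction on $i$. As $H^i(M;f_*\cG)=H^i(S;\cG)=0$, it follows that $H^i(M;\cF)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homotopy}]
By Theorem \ref{thm:D}, the cohomology of $Z$ with arbitrary local coefficients vanishes above degree $\dim Z+g-2$. By Wall's theorem \cite{Wall}, a connected CW complex whose cohomology with all local coefficients vanishes above a degree $N \geq 3$ is homotopy equivalent to one of dimension at most $N$.
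\end{proof}

For the lower bounds we use the following known classes.

\begin{lem}\label{lem:top}
Let $k=\bC$ and let $M$ be one of the spaces in Table \ref{table}. The corresponding orbifold has a finite \'etale cover by a smooth variety $M'$ such that $H^{\dim M+q(M)}(M';\bQ) \neq 0$.
\end{lem}

\begin{proof}
Fullarton and Putman \cite[Theorem A]{FuP} show that the level $3$ cover $M_g(3)$ of $M_g$ has non-zero rational cohomology in degree $4g-5$. Brendle, Broaddus and Putman \cite[Theorem A]{BBP} show the same for a level $3$ cover of $M_{g,r}$, $r \geq 1$, in degree $4g-4+r$. In the remaining cases, pull back to $M_g(3)$. This gives a smooth projective morphism $M' \to M_g(3)$ with connected fibres of dimension $N=r$ or $N=g$. Its rational Leray spectral sequence degenerates, by Deligne's theorem, and $E_2^{4g-5,2N} \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (ii)]
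Suppose that a finite cover of $M$ were a union of $q(M)$ affine open subsets. Applying Lemma \ref{lem:descent} to the direct image of the constant sheaf $\bQ$ on $M'$ would contradict Lemma \ref{lem:top}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Let $f : S \to M$ be a finite cover as in Theorem \ref{thm:B} (i), and $\cF$ be a coherent analytic sheaf on $M^{\an}$. The variety $M$ is normal, so the trace exhibits $\cO_M$ as a direct summand of $f_*\cO_S$. Hence $\cF$ is a direct summand of $f_*f^*\cF$, and $H^i(M^{\an};\cF)$ injects into $H^i(S^{\an};f^*\cF)$. The space $S^{\an}$ is covered by $q(M)+1$ Stein open sets whose intersections are Stein. By Cartan's Theorem B, the latter group is computed by the alternating \v{C}ech complex of this cover, and so vanishes for $i>q(M)$.

Direct image from the orbifold to its coarse space is exact and preserves coherence. So the Dolbeault cohomological dimension of the orbifold is at most $q(M)$.

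The opposite inequality is proved as in \cite{FuP, Mondello}. By Lemma \ref{lem:top} and the Fr\"olicher spectral sequence, $H^i((M')^{\an};\Omega^j) \neq 0$ for some $j$ and some $i \geq q(M)$. The direct image of $\Omega^j$ is a holomorphic vector bundle on the orbifold with the same cohomology. \qed

\end{document}
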